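\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{result}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Conventions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{\C P^2}
\newcommand{\CPb}{\overline{\C P}{}^2}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inter}{int}

\begin{document}
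\title[Selfdual Kummer spaces]{Selfdual Kummer spaces, hyperbolic geometry\\
and the geography of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the Jones and Tod construction to closed hyperbolic $3$-manifolds
with an orientation reversing involution, and desingularise the resulting
selfdual orbifolds. We deduce that every closed simply connected smooth
$4$-manifold with $2\chi\leq3\tau$, satisfying the $11/8$ inequality if it is
spin, is homeomorphic to a selfdual manifold. In particular every positive
multiple of $16$ is the signature of a simply connected spin selfdual
manifold, and there are selfdual metrics of negative scalar curvature on
manifolds homeomorphic to $4\CP$ and to $9\CP\cs\CPb$. We also show that
$k\CP\cs\ell\CPb$, with its standard smooth structure, admits a selfdual
metric whenever $k\geq5\ell+7$.
\end{abstract}
\maketitle

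\section{Introduction}

An oriented conformal $4$-manifold is selfdual if the antiselfdual part $W^-$
of its Weyl tensor vanishes~\cite{AHS}. It is an old problem to decide which
closed simply connected $4$-manifolds carry such a structure.
Taubes~\cite{Taubes1} proved that $M\cs n\CP$ does so for every $M$ once $n$ is
large, but his theorem gives no bound for $n$ in terms of the intersection
form, and it produces no spin manifolds. The geography problem, which asks for
the intersection forms that occur, has therefore remained open.

Write $k=b_+$ and $\ell=b_-$. To our knowledge the best published results are
these. All the manifolds $k\CP$ are selfdual~\cite{DF,Floer,LeBrun3}, and they
carry selfdual metrics of negative scalar curvature if $k\geq5$~\cite{LM}.
Rollin and Singer~\cite{RS} treated $10\CP\cs\CPb$, from which connected sums
give the range $k\geq10\ell$. Donaldson and Friedman~\cite{DF} treated the sum
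of $N$ reversed K3 surfaces with at least $2N+1$ copies of $\CP$, for which
$\ell=3N$ and $k\geq7\ell+1$. The only spin homotopy types known to occur are
those of $S^4$ and the K3 surface.

We solve the geography problem in the region $2\chi\leq3\tau$, that is,
$k\geq5\ell+4$, leaving aside only the even forms which the $11/8$ conjecture
says are not realised by any smooth manifold. This is the region in which the
strict Hitchin--Thorpe inequality fails, so that, apart from the K3 surface, it
contains no Einstein manifolds~\cite{Besse}.

\begin{result}
Let $M$ be a closed, oriented, simply connected smooth $4$-manifold with
$2\chi(M)\leq3\tau(M)$. If $M$ is spin, suppose that
$b_2(M)\geq\frac{11}8\tau(M)$. Then $M$ is homeomorphic, preserving
orientation, to a smooth manifold with a selfdual metric of negative scalar
curvature. Furthermore, the standard smooth manifold $k\CP\cs\ell\CPb$ admits a
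selfdual metric whenever $k\geq5\ell+7$.
\end{result}

Our starting point is the Jones and Tod construction~\cite{JT}, in the form
developed by Calderbank and Pedersen~\cite{CP}. A selfdual space is built from
an Einstein--Weyl $3$-manifold $B$ and a monopole, and one is free to change
the monopole while keeping $B$ fixed. Over a closed base this gives only
conformally flat spaces. However, an involution of $B$ with isolated fixed
points can be lifted so as to reverse the fibres, and the singularities of the
quotient can be replaced by Eguchi--Hanson spaces. For $B=T^3$ this is the
Kummer construction of the K3 surface, and for $B=S^3$ it gives $4\CP$;
see~\cite{LS,HI}. Hyperbolic bases have two advantages:
\begin{enumerate}
\item If the quotient of $B$ has $b_1=0$, then for a generic scale of the
monopole there is no obstruction to the desingularisation.
\item The number of fixed points can be any positive even integer, even when
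the quotient is required to be simply connected.
\end{enumerate}

Several nearby ideas should be acknowledged. The use of conformally flat
orbifolds to obtain simply connected examples goes back to LeBrun and
Singer~\cite{LS}, and underlies~\cite{RS} and~\cite{LM}. Panov and
Petrunin~\cite{PP} constructed hyperbolic orbifolds whose underlying spaces
have prescribed fundamental group, and resolved the associated twistor spaces
to obtain complex threefolds. Foscolo~\cite{Foscolo} studied monopoles over
$T^3/{\pm1}$, and Taubes~\cite{Taubes2} used hyperbolic knot complements to
build almost antiselfdual metrics on homotopy K3 surfaces.

In section~\ref{SOO} we recall the gluing theorem for selfdual orbifolds and
give a cohomological test for its hypothesis. The first of the above points is
established in section~\ref{MAI}, and the second in section~\ref{HB}, where we
make an arbitrary base hyperbolic by Dehn surgery on one knot, without changing
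its fundamental group. Section~\ref{SS} follows the effect of this surgery in
four dimensions. The final section contains the examples, and the theorem above
is the combination of Theorems~\ref{geog} and~\ref{standard}.

We do not determine the smooth structure of our manifolds in the spin case, or
when $5\ell+4\leq k\leq5\ell+6$. In the smallest case this leaves an
alternative, proved in Theorem~\ref{four}: either the moduli space of selfdual
structures on $4\CP$ is disconnected, or $4\CP$ has an exotic smooth structure.
Our method gives no information about the region $2\chi>3\tau$.

\section{Selfdual orbifolds and obstructions}\label{SOO}

\begin{conv} All $4$-orbifolds are compact and oriented, with isolated
singularities. Fundamental groups and Betti numbers of orbifolds are those of
the underlying topological spaces. A scalar-flat K\"ahler surface is selfdual
for the orientation opposite to the complex one, and we use this opposite
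orientation unless we say otherwise. Thus blowing up a point adds a copy of
$\CP$, and the resolution of $\R^4/{\pm1}$ is the disc bundle $\Delta$ of Euler
number $+2$ over $S^2$.
\end{conv}

Fix a metric in the conformal class. Let $\cW^\pm=S^2_0\Lambda^2_\pm$ be the
bundles of selfdual and antiselfdual Weyl tensors, and let $\cD_\pm$ be the
linearisations of $W^\pm$, acting on sections of $S^2_0T^*$.

\begin{defn} A selfdual orbifold is \emph{unobstructed} if the formal adjoint
$\cD_-^*$ has trivial kernel.
\end{defn}

Two points of orbifolds are \emph{complementary} if there is an orientation
reversing isometry between their tangent cones. One can then remove a
neighbourhood of each and identify the boundaries. For smooth points this is
the ordinary connected sum. The following theorem is due to Donaldson and
Friedman and to Floer for smooth points, to LeBrun and Singer for the group
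$\{\pm1\}$, and to Kovalev and Singer in general; see also~\cite{AV}.

\begin{thm}\label{glue}\textup{\cite{DF,Floer,LS,KS}}
Suppose that a manifold is obtained from finitely many unobstructed selfdual
orbifolds by connected sums at pairs of complementary points. Then it admits a
family of selfdual conformal structures which converge to the given ones, in
$C^2$ on compact sets away from these points, as the necks shrink.
\end{thm}

The projective plane $\CP$ is unobstructed. We shall also use the
asymptotically locally Euclidean scalar-flat K\"ahler metrics on the minimal
resolutions of the cyclic singularities $\frac12(1,1)$, $\frac13(1,1)$ and
$\frac13(1,2)$. These are the metrics of Eguchi and Hanson, of
LeBrun~\cite{LeBrun2}, and of Gibbons and Hawking. Their one point conformal
compactifications are unobstructed selfdual orbifolds~\cite{KS,LM}, and taking
the connected sum with one of them resolves the corresponding singularity.

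Our other building blocks are conformally flat. On a conformally flat
$4$-manifold the conformal vector fields form a local system $\g$ with fibre
$\so(5,1)$, and the obstruction space is controlled by its cohomology.

\begin{prop}\label{flat} Let $G$ be a finite group acting on a closed oriented
conformally flat $4$-manifold $M$ by orientation preserving conformal
transformations, freely outside a finite set. If $H^2(M,\g)^G=0$, then $M/G$ is
unobstructed.
\end{prop}
\begin{proof} Choose a $G$-invariant metric in the conformal class. By Gasqui
and Goldschmidt~\cite{GG} (see also~\cite{BG}), $\g$ is resolved by the sheaves
of smooth sections in the complex
\begin{equation*}
T\longrightarrow S^2_0T^*\xrightarrow{\;\cD_++\cD_-\;}\cW^+\oplus\cW^-
\xrightarrow{\;\cD_+^*-\cD_-^*\;}S^2_0T^*\longrightarrow T^*.
\end{equation*}
An element of the kernel of $\cD_-^*$ on $M/G$ is an invariant section $\Psi$
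of $\cW^-$ which is a cocycle of this complex. By hypothesis
$\Psi=\cD_+h+\cD_-h$ for some $h$. Since $\cW^+$ and $\cW^-$ are orthogonal,
\begin{equation*}
\|\Psi\|^2=\langle\Psi,\cD_-h\rangle=\langle\cD_-^*\Psi,h\rangle=0.\qedhere
\end{equation*}
\end{proof}

\section{Monopoles and involutions}\label{MAI}

Let $(B,\mathsf c_B,D^B)$ be an oriented Einstein--Weyl $3$-manifold, and let
$(w,A)$ satisfy the monopole equation $*D^Bw=dA$, with $w$ nowhere zero. Then
\begin{equation}\label{JT}
\mathsf c_B+w^{-2}(dt+A)^2
\end{equation}
is selfdual; see~\cite{JT} and~\cite[section~4]{CP}. Reversing the orientation
of $B$ changes the sign of $A$. Hence if $\iota$ is an orientation reversing
automorphism of the Weyl structure with $\iota^*w=w$ and $\iota^*A=-A$, then
$(x,t)\mapsto(\iota x,-t)$ preserves both~\eqref{JT} and the four dimensional
orientation. The quotient is again selfdual, although the symmetry
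$K=\partial/\partial t$ is now defined only up to sign. We first describe the
topology of these quotients, allowing a boundary for later use.

\begin{defn} A \emph{Kummer base} is a compact connected $3$-orbifold $Y$ whose
singular set is a nonempty finite set of interior points, each modelled on
$\R^3/{\pm1}$. Thus $Y=B/\iota$, where the orientation double cover $B$ is a
connected manifold. With $D^2\subset\C$ the unit disc, put
\begin{equation*}
O(Y)=\partial(B\times D^2)\big/\bigl((x,\zeta)\sim(\iota x,\overline\zeta)\bigr).
\end{equation*}
This oriented orbifold has two points of type $\R^4/{\pm1}$ over each singular
point of $Y$. The \emph{Kummer space} $X(Y)$ is the closed manifold obtained by
replacing a neighbourhood of each of them by a copy of $\Delta$.
\end{defn}

The map $(x,\zeta)\mapsto(x,\overline\zeta)$ reverses the orientation of
$O(Y)$, so $X(Y)$ does not depend on how $B$ is oriented. If $Y$ is closed, then
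$O(Y)=(B\times S^1)/\Z_2$. In this case the links of the singular points of $Y$
are projective planes which together bound a compact $3$-manifold, so their
number is even.

\begin{prop}\label{top} For any Kummer base, the projection induces an
isomorphism $\pi_1X(Y)\cong\pi_1Y$. If $Y$ is closed with $2m$ singular points,
then $\chi(X(Y))=6m$ and $\tau(X(Y))=4m$.
\end{prop}
\begin{proof} Since $\Delta$ is simply connected, van Kampen's theorem gives
$\pi_1X(Y)\cong\pi_1O(Y)$. The projection $O(Y)\to Y$ has the section
$\zeta=1$, and is a circle bundle over the smooth interior of $Y$. Every loop
can be moved into this circle bundle, so $\pi_1O(Y)$ is generated by the image
of the section and the class of the fibre. The latter is trivial, because the
fibre over a singular point is an interval. This proves the first claim.

In the closed case $O(Y)$ has $4m$ singular points, so
$\chi(X(Y))=\frac12(0-4m)+2\cdot4m=6m$. The complement of the singular points
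has signature zero, since it has an orientation reversing diffeomorphism, and
each copy of $\Delta$ adds $1$.
\end{proof}

In particular, if $Y$ is closed and simply connected, then
\begin{equation}\label{betti}
b_+(X(Y))=5m-1,\qquad b_-(X(Y))=m-1.
\end{equation}

Now suppose that $Y$ is closed and \emph{hyperbolic}, by which we mean that $B$
has an $\iota$-invariant metric $g_B$ of curvature $-1$. This is an
Einstein--Weyl structure, and every constant $w>0$ is a monopole with $A=0$.
Taking $\zeta=e^{it}$, we obtain from~\eqref{JT} the metrics
\begin{equation*}
g_w=g_B+w^{-2}dt^2
\end{equation*}
on $O(Y)$. They are all locally isometric, but their conformal holonomy depends
on $w$, and we use this to remove the obstructions.

\begin{prop}\label{unob} If $Y$ is a closed hyperbolic Kummer base with
$b_1(Y)=0$, and $1/w\notin\Z$, then $(O(Y),g_w)$ is unobstructed.
\end{prop}
\begin{proof} In upper half space coordinates on $\cH^3$, with $\theta=t/w$, we
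have
\begin{equation*}
g_w=r^{-2}(dx^2+dy^2+dr^2+r^2d\theta^2).
\end{equation*}
Hence $B\times S^1$ is conformally flat with holonomy in
$\SO(3,1)\times\SO(2)$. The group $\pi_1B$ acts through the first factor, and
the generator of $\pi_1S^1$ acts through the second, as a rotation by $2\pi/w$.
Accordingly
\begin{equation*}
\g=\so(3,1)\oplus(\R^{3,1}\otimes\R^2)\oplus\R K,
\end{equation*}
and the involution preserves this splitting. We apply the K\"unneth formula to
each summand.

For the first, $H^0(B,\so(3,1))=0$ because $B$ has no Killing fields, and
$H^1(B,\so(3,1))=0$ by Calabi--Weil rigidity~\cite{Weil}. The other two
cohomology groups vanish by Poincar\'e duality, so this summand contributes
nothing.

For the second, a nontrivial rotation of $\R^2$ has neither invariants nor
coinvariants. Thus $H^*(S^1,\R^2)=0$ when $1/w\notin\Z$, and this summand
contributes nothing either, whatever $H^*(B,\R^{3,1})$ may be.

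The third summand is a trivial local system on which the involution acts by
$-1$. Using superscripts for the $\pm1$ eigenspaces of $\iota^*$, and recalling
that $dt$ changes sign, we find
\begin{equation*}
H^2(B\times S^1,\g)^{\Z_2}\cong H^2(B,\R)^-\oplus\bigl(H^1(B,\R)^+\wedge dt\bigr).
\end{equation*}
Since $\iota$ reverses orientation, the Hodge star operator identifies
$H^2(B,\R)^-$ with $H^1(B,\R)^+=H^1(Y,\R)=0$. Proposition~\ref{flat} now
applies.
\end{proof}

\begin{thm}\label{kummer} Let $Y_1,\dots,Y_j$, with $j\geq1$, be closed
hyperbolic Kummer bases with $b_1(Y_i)=0$, and let $q\geq0$. Then
\begin{equation*}
X(Y_1)\cs\cdots\cs X(Y_j)\cs q\CP
\end{equation*}
admits selfdual metrics of negative scalar curvature.
\end{thm}
\begin{proof} By Proposition~\ref{unob}, we may apply Theorem~\ref{glue} to the
orbifolds $O(Y_i)$, together with $q$ copies of $\CP$ and one compactified
Eguchi--Hanson space for each singular point.

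To find the sign of the Yamabe constant, note that $g_w$ has scalar curvature
$s=-6$. Points have zero capacity in four dimensions, so there is a smooth
function $u$ on $O(Y_1)$, supported away from the gluing points, with
$\int(6|du|^2+su^2)<0$. This inequality persists when the necks are small.
Hence the Yamabe constant is negative, and the conformal class contains a
metric of negative scalar curvature.
\end{proof}

\begin{rem} The parameters agree with the index theorem. If $Y$ has $2m$
singular points and $b_1(Y)=0$, then the Lefschetz formula gives $b_1(B)=m-1$.
The solutions $(w,A)$ with $w$ constant and $A$ harmonic therefore depend on
$m$ parameters. Each of the $4m$ Eguchi--Hanson spaces brings three more, and
the total $13m$ is the expected dimension $\frac12(29\tau-15\chi)$ of the
moduli space.
\end{rem}

\section{Hyperbolic bases}\label{HB}

We need hyperbolic Kummer bases which are simply connected and have a
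prescribed number of singular points. We obtain them by Dehn surgery on a knot
whose complement is hyperbolic, but whose longitude is null-homotopic in the
underlying space of the complement. In a manifold this would contradict Dehn's
lemma. Here it is possible because the null-homotopy may pass through the
singular points.

By a \emph{cone} we mean $D^3/{\pm1}$. For $m\geq1$, let $V$ be obtained from
$2m$ cones by attaching $2m$ one-handles so that the result is connected. Thus
$V$ is the boundary connected sum of the cones with one further handle. It is
unique up to diffeomorphism, because the feet of the handles lie in connected
nonorientable surfaces, where any two embeddings of a finite union of discs are
isotopic. Let $H$ be its orientation double cover, which is a handlebody.

\begin{prop}\label{curve} There is a simple closed curve $c\subset\partial V$,
whose preimage $C\subset\partial H$ has two components, with the following
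properties.
\begin{enumerate}
\item $c$ is null-homotopic in $V$.
\item The components of $C$ and of $\partial H\smallsetminus C$ are
$\pi_1$-injective in $H$.
\item Let $C'$ be a tubular neighbourhood of $C$ in $\partial H$. Then any
$\pi_1$-injective map of an annulus into $H$, with boundary in $C'$, is
homotopic relative to its boundary to a map into $C'$.
\end{enumerate}
\end{prop}
\begin{proof} We build a model of $H$. Let $P$ be a pair of pants with boundary
circles $c,c_1,c_2$. Let $\widetilde P\to P$ be a double cover, branched at
$2m-2$ interior points and trivial over each boundary circle; for $m=1$ it
consists of two copies of $P$. If $\sigma$ is the deck transformation, define
$\iota(p,s)=(\sigma p,-s)$ on $\widetilde P\times[-1,1]$. On the solid torus
$U=S^1\times D^2\subset\C^2$, define $\iota(z,\zeta)=(\overline z,-\zeta)$.
These involutions reverse orientation, and have $2m-2$ and $2$ fixed points
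respectively.

For $j=0,1,2,3$, let $A_j\subset\partial U$ be the product of $S^1$ with a
short arc centred at $i^j$, so that $\iota$ interchanges $A_0$ with $A_2$, and
$A_1$ with $A_3$. Glue one of the annuli of $\partial\widetilde P\times[-1,1]$
over $c_1$ to $A_0$, and one of those over $c_2$ to $A_1$, compatibly with the
orientations. Glue their images under $\iota$ to $A_2$ and $A_3$ by
equivariance.

The quotient of the result is $V$. Indeed, $U/\iota$ consists of two cones
joined by a one-handle. Also $P$ is a regular neighbourhood of
$c_1\cup\gamma\cup c_2$, where $\gamma$ is an arc through all the branch
points, and the part lying over $\gamma$ adds a chain of $2m-2$ cones and
$2m-1$ one-handles. We identify $P$ with
$(\widetilde P\times\{0\})/\iota\subset V$, which defines $c$. The class of $c$
is a product of conjugates of $c_1^{\pm1}$ and $c_2^{\pm1}$, and these circles
lie in $U/\iota$, which retracts onto an interval. This proves (i).

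The handlebody $H$ is homotopy equivalent to the complex $Z$ obtained from
$\widetilde P$ by identifying each of the four circles over $c_1\cup c_2$ with
the core of $U$. Give $\widetilde P$ a hyperbolic metric whose boundary circles
are geodesics of equal length, and make the identifications isometric. Then $Z$
is locally CAT$(-1)$, since near the core it consists of four half-planes glued
along a geodesic~\cite[II.11]{BH}.

The surface $\partial H\smallsetminus C$ retracts onto the union of
$\widetilde P\times\{\pm1\}$ and the four annuli of $\partial U$ lying between
the $A_j$. Collapsing these annuli to circles gives a hyperbolic surface with
geodesic boundary, which maps to $Z$. The two sides of each such circle go to
different half-planes, so this map is locally an isometric embedding. It is
therefore $\pi_1$-injective on each component~\cite[II.4.14]{BH}. Since $C$
consists of closed geodesics of $Z$, we obtain (ii).

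Finally, $C$ is embedded in $Z$, so its lifts to the universal cover are
disjoint geodesic lines. A nontrivial deck transformation has a unique axis,
and so cannot preserve two of them. An annulus as in (iii) therefore lifts to a
strip with both edges in the same lift of a component of $C'$. As $H$ is
aspherical, (iii) follows.
\end{proof}

To embed $V$ we use a theorem of Myers~\cite{Myers}, in the following form. Let
$J$ be a nonempty union of disjoint properly embedded arcs in a compact
connected $3$-manifold, orientable or not, and suppose that $J$ meets every
boundary component at least twice. Then $J$ is homotopic, relative to its
endpoints, to such a union of arcs whose exterior is \emph{excellent}: it is
Haken, $P^2$-irreducible, boundary irreducible, atoroidal and anannular. By
Thurston's hyperbolisation theorem~\cite{Thurston}, an excellent manifold whose
boundary components have negative Euler characteristic is hyperbolic with
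totally geodesic boundary.

\begin{prop}\label{knot} Let $Y_0=B_0/\iota$ be a closed Kummer base. Then the
smooth part of $Y_0$ contains a knot $c$, with a solid torus neighbourhood $N$,
such that:
\begin{enumerate}
\item some longitude $\lambda\subset\partial N$ is null-homotopic in
$Y_0\smallsetminus\inter N$;
\item the complement in $B_0$ of the preimage of $c$ has a complete hyperbolic
metric of finite volume.
\end{enumerate}
\end{prop}
\begin{proof} Remove small cones about the $2m$ singular points, and join their
boundaries cyclically by $2m$ arcs with excellent exterior. The cones and the
thickened arcs form a copy of $V$. Since $\chi(\partial V)=-2m<0$, the exterior
is hyperbolic with totally geodesic boundary, and hence so is its preimage $E$
in $B_0$. Thus $B_0=E\cup H$, where $E$ is irreducible, has incompressible
boundary and contains no incompressible torus, and every properly embedded
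incompressible annulus in $E$ is boundary parallel.

Take $c$ and $C$ from Proposition~\ref{curve}, and let $\lambda$ be the
push-off of $c$ into the interior of $V$. Pushing the null-homotopy of $c$
inwards as well gives (i).

For (ii), put $Q=B_0\smallsetminus C$ and $F=\partial H\smallsetminus C$. The
surface $F$ is incompressible in $H$ by~\ref{curve}(ii). It is incompressible
in $E$ because $C$ is essential in $\partial E$. Therefore $Q$ is irreducible,
and $\pi_1E$ injects into $\pi_1Q$. In particular $\pi_1Q$ contains the
fundamental group of a closed hyperbolic surface. It follows that $Q$ is not
Seifert fibred, since otherwise a subgroup of finite index in $\pi_1Q$ would be
the product of a free group with $\Z$.

Let $T\subset Q$ be an incompressible torus, isotoped to meet $F$ transversely
in as few circles as possible. These circles are essential in both surfaces.
There is at least one, since neither $E$ nor $H$ contains an incompressible
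torus. They cut $T$ into incompressible annuli, lying alternately in $E$ and in
$H$.

Each annulus in $E$ is parallel to an annulus $A\subset\partial E$. If $A$
missed $C$, we could reduce the number of circles. Also the two components of
$C$ are not parallel, by~\ref{curve}(iii). Hence $A$ contains exactly one of
them, as its core. After an isotopy of $T$ in $Q$ we may therefore assume that
all these annuli $A$, and so all the circles of $T\cap F$, lie in $C'$.
By~\ref{curve}(iii), the annuli in $H$ can now also be homotoped into $C'$,
relative to their boundaries. Pushing these homotopies slightly off
$\partial H$, we see that $T$ is homotopic in $Q$ into a punctured tubular
neighbourhood of one component of $C$. So $T$ is peripheral, and Thurston's
hyperbolisation theorem gives (ii).
\end{proof}

Let $\mu\subset\partial N$ be the meridian, and let $Y_n$ be obtained from
$Y_0\smallsetminus\inter N$ by Dehn filling along $\mu+n\lambda$. For $n=0$
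this returns $Y_0$.

\begin{thm}\label{hyp} The Kummer bases $Y_n$ all have the same fundamental
group and the same number of singular points, and $Y_n$ is hyperbolic for all
large $n$.
\end{thm}
\begin{proof} The class of $\mu+n\lambda$ in
$\pi_1(Y_0\smallsetminus\inter N)$ is independent of $n$,
by~\ref{knot}(i), and the surgery avoids the singular points. The double cover
$B_n$ is obtained by filling both cusps of the manifold in~\ref{knot}(ii) along
slopes which tend to infinity with $n$. It is therefore hyperbolic for large
$n$, by the hyperbolic Dehn surgery theorem~\cite{Thurston}. Finally, a smooth
finite group action on a closed hyperbolic $3$-manifold is smoothly conjugate
to an isometric action~\cite{DL}.
\end{proof}

\section{Spin structures and stabilisation}\label{SS}

Write $X_n=X(Y_n)$. The part of $X_0$ over $N$ is $N\times S^1$, and $X_n$ is
obtained by removing this piece and regluing it by the linear map of
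$\partial N\times S^1=T^3$ which sends $\mu$ to $\mu+n\lambda$ and fixes
$\lambda$ and the fibre.

\begin{prop}\label{spin} If $n$ is even, then $X_n$ is spin if and only if
$X_0$ is.
\end{prop}
\begin{proof} The spin structures on $T^3$ form an affine space over
$H^1(T^3,\Z_2)$, and the translation invariant one is fixed by every
orientation preserving linear map. For even $n$ the regluing map is the
identity modulo $2$, so it fixes all of them. Hence spin structures on the two
pieces match before regluing if and only if they match afterwards.
\end{proof}

We do not know whether $X_n$ is diffeomorphic to $X_0$, but the two become
diffeomorphic after a single stabilisation. This is familiar behaviour for
surgeries on tori (compare~\cite{BS}). In our situation it follows from two
consequences of the definition of $X(Y)$.
\begin{itemize}
\item Attaching a handle to $Y$ attaches a five dimensional handle of the same
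index to $(B\times D^2)/\Z_2$. Thus a boundary connected sum of bases gives a
connected sum of Kummer spaces, and a two-handle gives a surgery on a circle.
\item If $Y^\circ$ is the complement of a small open ball in the smooth part of
$Y$, then $X(Y^\circ)$ is obtained from $X(Y)$ by surgery on a fibre.
\end{itemize}
Recall also that surgery on a circle in a simply connected $4$-manifold which
is not spin amounts to connected sum with $\CP\cs\CPb$, for either
framing~\cite[section~5.2]{GS}.

\begin{prop}\label{stab} If $n$ is even, then $X(Y_n^\circ)$ is diffeomorphic to
$X(Y_0^\circ)$, preserving orientation.
\end{prop}
\begin{proof} The base $Y_n^\circ$ is obtained from
$Y_0\smallsetminus\inter N$ by attaching a two-handle along $\mu+n\lambda$. Let
$\widehat X=X(Y_0\smallsetminus\inter N)$, which contains
$\partial N\times D^2$, and identify $\partial N$ with $\R^2/\Z^2$. Then
$X(Y_n^\circ)$ is obtained from $\widehat X$ by surgery on a straight circle of
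slope $\mu+n\lambda$ in $\partial N\times\{0\}$, with a constant normal
framing.

A constant frame defines a map $f$ from $\partial N$ to the oriented frame
bundle of $\widehat X$. The tangent vector and normal framing of our circle
differ from $f$ by a constant matrix, which we may take in $\GL^+(4,\R)$. They
therefore define a loop freely homotopic to $f_*(\mu)f_*(\lambda)^n$. Now
$\lambda$ is null-homotopic in $\widehat X$, by Propositions~\ref{top}
and~\ref{knot}. Hence $f_*(\lambda)$ comes from $\pi_1\GL^+(4,\R)=\Z_2$, and
for even $n$ all these loops are freely homotopic.

By the Smale--Hirsch theorem, the corresponding framed circles are regularly
homotopic. A generic regular homotopy of a circle in a $4$-manifold is an
isotopy, so the surgeries give the same manifold.
\end{proof}

\section{Simply connected selfdual manifolds}\label{SC}

It remains to choose the initial base $Y_0$, which need not carry any geometric
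structure.

\subsection*{Odd intersection forms}

The suspension of $\R P^2$ is the quotient of $S^3$ by
$\mathrm{diag}(1,-1,-1,-1)$. Let $Y_0$ be the connected sum, at smooth points,
of $m$ copies of it. This is a simply connected Kummer base with $2m$ singular
points.

Its Kummer space is not spin. To see this, take a great $2$-sphere through the
two fixed points in one copy of $S^3$, chosen to miss the balls used in the
connected sum, and place it at $\zeta=1$. It has trivial normal bundle, so its
image in $O(Y_0)$ has rational self-intersection zero. Its proper transform $S$
meets two exceptional spheres $E_1,E_2$ transversely once each, and misses the
others. With suitable orientations, $S-\frac12(E_1+E_2)$ is then orthogonal to
the exceptional spheres and has square zero. Since $E_i^2=2$, we get $S^2=1$.

By Theorem~\ref{hyp}, Propositions~\ref{top} and~\ref{spin},
and~\eqref{betti}, taking $n$ large and even gives a simply connected
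hyperbolic base whose Kummer space $X^{\mathrm{odd}}_m$ is simply connected and
not spin, with $b_+=5m-1$ and $b_-=m-1$.

\subsection*{Even intersection forms}

For $r\geq1$ let $\Sigma$ be a double cover of $\C P^1$ branched at $4r$
points. Let $B_0=\Sigma\times S^1$, with $\iota$ the product of the deck
transformation and a reflection. There are $8r$ fixed points, so $m=4r$. The
Kummer space is the minimal resolution of $(\Sigma\times T^2)/\Z_2$. This is an
elliptic surface over $\C P^1$ with a section and with $4r$ singular fibres of
type $I_0^*$. It is therefore the surface $E(2r)$, which is simply connected
and spin~\cite[section~3.3]{GS}.

As before, surgery gives a simply connected hyperbolic base whose Kummer space
$X^{\mathrm{ev}}_r$ is simply connected and spin, with $\tau=16r$ and
$b_-=4r-1$. These two families are all that we need.

\begin{thm}\label{geog} Let $M$ be a closed, oriented, simply connected smooth
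$4$-manifold with $2\chi\leq3\tau$, and suppose that $b_2\geq\frac{11}8\tau$ if
$M$ is spin. Then $M$ is homeomorphic, preserving orientation, to a smooth
manifold with a selfdual metric of negative scalar curvature.
\end{thm}
\begin{proof} With $k=b_+(M)$ and $\ell=b_-(M)$, the hypothesis
$2\chi\leq3\tau$ reads $k\geq5\ell+4$. By the classification of indefinite
unimodular forms and the theorems of Donaldson~\cite{Donaldson} and
Freedman~\cite{Freedman}, closed simply connected smooth $4$-manifolds are
determined up to oriented homeomorphism by $k$, $\ell$ and whether they are
spin.

If $M$ is not spin, it is therefore homeomorphic to
\begin{equation*}
X^{\mathrm{odd}}_{\ell+1}\cs(k-5\ell-4)\CP.
\end{equation*}
If $M$ is spin, then $\tau=16r$ by Rokhlin's theorem, with $r\geq1$, and our two
inequalities say that $3r\leq\ell\leq4r-1$. Put $j=4r-\ell$, so that
$1\leq j\leq r$, and write $r=r_1+\cdots+r_j$ with all $r_i\geq1$. Then
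\begin{equation*}
X^{\mathrm{ev}}_{r_1}\cs\cdots\cs X^{\mathrm{ev}}_{r_j}
\end{equation*}
is spin, with $\tau=16r$ and $b_-=4r-j=\ell$, and so is homeomorphic to $M$. In
both cases Theorem~\ref{kummer} provides the metric.
\end{proof}

\subsection*{Standard smooth structures}

We first identify the stabilisation of $X^{\mathrm{odd}}_m$. The Kummer space
of a cone is the resolution of the suspension of $\R P^3$, that is, a union of
two copies of $\Delta$. It is simply connected, has $b_2=\tau=2$, and carries an
effective action of $T^2$. By the classification of Orlik and
Raymond~\cite{OR}, it is $2\CP$ with its essentially unique torus action. In
particular, the complement in $2\CP$ of a tubular neighbourhood of an invariant
sphere of square $2$ is again $\Delta$.

The cell decomposition of $\R P^2$ shows that its suspension, with a ball
removed, consists of two cones, a one-handle and a two-handle. For the base
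$Y_0$ used in the odd case, $Y_0^\circ$ is therefore the boundary connected sum
of $2m$ cones with $m$ two-handles attached. Hence $X(Y_0^\circ)$ is obtained
from $4m\CP$ by surgery on $m$ circles, and Proposition~\ref{stab} gives a
diffeomorphism
\begin{equation}\label{dissolve}
X^{\mathrm{odd}}_m\cs\CP\cs\CPb\cong5m\CP\cs m\CPb.
\end{equation}
To introduce the summand $\CPb$ while remaining selfdual, we use an orbifold of
the kind considered by Rollin and Singer~\cite{RS}.

\begin{thm}\label{standard} The smooth manifold $k\CP\cs\ell\CPb$ admits a
selfdual metric whenever $\ell\geq0$ and $k\geq5\ell+7$.
\end{thm}
\begin{proof} The case $\ell=0$ is known, so let $\ell\geq1$. Consider a
cocompact Fuchsian group
\begin{equation*}
\Gamma=\langle a_1,a_2,a_3,a_4\mid a_1^2,\ a_2^2,\ a_3^2,\ a_4^3,\
a_1a_2a_3a_4\rangle.
\end{equation*}
Send $a_1,a_2,a_3$ to the permutations $(12)(34)$, $(34)$, $(23)$. Their product
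has order three, so this defines a homomorphism from $\Gamma$ onto the
octahedral group $S_4\subset\SO(3)$, with torsion-free kernel $\Gamma_0$. The
orbifold $R=(\cH^2\times S^2)/\Gamma$ is conformally flat. It has six singular
points of type $\frac12(1,1)$, and one each of types $\frac13(1,1)$ and
$\frac13(1,2)$.

Here $\g=\so(2,1)\oplus(\R^{2,1}\otimes\R^3)\oplus\so(3)$. The first two
summands have no invariants under $\Gamma_0$, and the third has none under
$S_4$. Thus $H^0(\Gamma,\g)=0$, and $H^2(\Gamma,\g)=0$ by Poincar\'e duality.
By the K\"unneth formula, the $S_4$-invariant part of
$H^2(\cH^2/\Gamma_0\times S^2,\g)$ is the sum of these two groups. Hence $R$ is
unobstructed, by Proposition~\ref{flat}.

The minimal resolution $\widetilde R$ fibres over $\C P^1$ with rational general
fibre, so it is a rational surface, and $b_2(\widetilde R)=2+6+1+2=11$. In the
complex orientation, the fibre over a cone point of order two is a chain of
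curves of squares $-2,-1,-2$. Blow down the middle curve and then one of the
end curves, $E_0$ say. This shows that, in our orientation,
\begin{equation*}
\widetilde R\cong(8\CP\cs\CPb)\cs2\CP,
\end{equation*}
where $E_0$ is a torus invariant sphere of square $2$ in the last summand. The
complement of a tubular neighbourhood of $E_0$ is therefore
$\Delta\cs8\CP\cs\CPb$.

Now let $Y$ be the hyperbolic base of $X^{\mathrm{odd}}_\ell$. Form the
connected sum of $O(Y)$ and $R$, using a singular point of $O(Y)$ and the
singular point of $R$ corresponding to $E_0$. Resolve all the other
singularities, and add $k-5\ell-7$ copies of $\CP$. The result is selfdual by
Theorem~\ref{glue} and Proposition~\ref{unob}. By the previous paragraph it is
diffeomorphic to
\begin{equation*}
X^{\mathrm{odd}}_\ell\cs8\CP\cs\CPb\cs(k-5\ell-7)\CP,
\end{equation*}
which is $k\CP\cs\ell\CPb$ by~\eqref{dissolve}.
\end{proof}

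\subsection*{Four projective planes}

On $k\CP$ with $k\geq5$, the scalar curvature can change sign along a path of
selfdual structures~\cite{LM}. For $k=4$ this is impossible
(cf.~\cite{LeBrun1}), and so the metrics on $X^{\mathrm{odd}}_1$ cannot be
deformations of the familiar ones.

\begin{thm}\label{four} There is a selfdual manifold homeomorphic to $4\CP$
whose conformal structure cannot be deformed, through selfdual structures, to
one with nonnegative Yamabe constant. Consequently, either $4\CP$ has an exotic
smooth structure, or its moduli space of selfdual conformal structures is
disconnected.
\end{thm}
\begin{proof} Take $X=X^{\mathrm{odd}}_1$, with a metric from
Theorem~\ref{kummer}. For any selfdual metric on $X$, the Gauss--Bonnet and
signature formulae give
\begin{equation*}
0=4\pi^2(2\chi-3\tau)
=\int_X\Bigl(\frac{s^2}{24}-\frac{|\mathrm{Ric}_0|^2}2\Bigr).
\end{equation*}
A scalar-flat selfdual metric would thus be Ricci-flat. The bundle
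$\Lambda^2_-$ would then be flat, and so trivialised by parallel forms,
contradicting $b_-(X)=0$. The Yamabe constant is therefore a continuous nowhere
zero function on the moduli space of $X$. It is negative at our metric, whereas
the standard $4\CP$ has selfdual metrics of positive scalar
curvature~\cite{LeBrun3}.
\end{proof}

\end{document}
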